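\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{propn}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\CR}{CR}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The nesting field determines the conformal loop ensemble via multiplicative cascades}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $\kappa\in(8/3,4]$ the nested CLE$_\kappa$ is a measurable function of its nesting field. The same holds for weighted nesting fields when the weights are positive, or belong to a class of centred laws that includes the Gaussian, and then the weights are recovered too. For these fields this answers a question of Miller, Watson and Wilson, whose answer was known only for the Gaussian free field. The proof identifies the multiplicative chaos of the nesting field with a cascade built on the loops. We continue this cascade analytically in its parameter until it collapses onto the CLE carpet.
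\end{abstract}
\maketitle

\section{Introduction}

Conformal loop ensembles (CLE$_\kappa$), introduced by Sheffield \cite{Sh}, are random collections of planar loops that model the scaling limit of all the interfaces of a critical lattice system. For $\kappa\in(8/3,4]$ the loops are simple and disjoint \cite{SW}, and in the nested ensemble a typical point is surrounded by infinitely many of them. Miller, Watson and Wilson \cite{MWW} showed that the number of loops surrounding the disc $B(z,\eps)$, minus its mean, converges as $\eps\to0$ to a conformally invariant random distribution $h$. This is the \emph{nesting field}. If one gives the loops i.i.d.\ weights and adds up the weights instead of counting, one obtains a \emph{weighted nesting field}.

One of these fields is well understood. For $\kappa=4$ and fair weights $\pm\pi$, it is the Gaussian free field (GFF). In that case the loops and their signs are measurable functions of the field, by a theorem of Miller and Sheffield (see \cite{ASW} for a proof). Among the questions that close \cite{MWW} is whether the other nesting fields with $\kappa\in(8/3,4]$ also determine their loops. The difficulty is that next to any given loop, and at every scale, smaller loops create fluctuations as large as the jump one wants to locate. For the GFF this is overcome by the uniqueness theory of local sets \cite{SS,ASW}. That theory rests on the Markov property of the field itself, and no such property is known for the other nesting fields. To our knowledge the GFF has remained the only settled case.

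In this article we show that \emph{for every $\kappa\in(8/3,4]$ the nesting field determines the whole nested} CLE$_\kappa$. More generally, Theorem \ref{main} states that the weighted field determines the loops and their weights in two situations. The first is that of arbitrary positive weights with finite variance. The second is that of weights with an exponential moment whose characteristic function is positive and vanishes at infinity, such as centred Gaussian weights. We do not settle fair $\pm1$ weights for $\kappa<4$, or the version of the question for $\kappa>4$; see Remark \ref{limits}.

Our starting point is an idea of Aru, Powell and Sep\'ulveda \cite{APS}, who proved a conjecture of A\"id\'ekon \cite{Ai}. They observed that conditioning the regularised exponential of the GFF on $n$ generations of loops gives an explicit power of the conformal radius. The Liouville measure is therefore the limit of a multiplicative cascade. They used this to build a measure from the loops, and we use it in the opposite direction. For the unweighted field, let $R_n(z)$ be the conformal radius of the $n$-th loop around $z$, and set
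\[
M_n^\gamma(dz)=e^{\gamma n}R_n(z)^{-\Delta(\gamma)}\,dz,
\]
where $\Delta(\gamma)$ is chosen to make this a martingale. For small imaginary $\gamma$ we identify the limit $M^\gamma$ with a renormalised exponential of $h$, so that it is a function of $h$. The cascade is analytic in $\gamma$, and so $M^\gamma$ is still a function of $h$ for all $\gamma<0$. Finally we let $\gamma\to-\infty$. The mass inside any single loop carries a factor $e^\gamma$ and disappears. The mass near the carpet survives, because $\Delta(\gamma)$ approaches the codimension of the carpet. This locates the outermost loops, and we iterate.

Several ingredients have precedents. Cascades on nested CLE$_\kappa$ are due to A\"id\'ekon \cite{Ai}, and $L^p$ bounds for cascades with a complex parameter go back to Biggins \cite{Bi}. Changing the weight of the loops around a point is a standard Coulomb gas device, in which weight zero gives the one-arm exponent; see \cite{CZ,SSW}. Schoug, Sep\'ulveda and Viklund \cite{SSV} combined imaginary chaos with the conditioning of \cite{APS} to compute the dimensions of level sets of the GFF. Our two-point bound is of the type used by Nacu and Werner \cite{NW}, and natural measures on the carpet were constructed in \cite{MSc}. Among related results, \cite{APP} compares the thick points of the GFF with its nested loops, and \cite{CGS} reconstructs the Ising magnetisation field from its interfaces. Neither recovers loops from a non-Gaussian field.

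Section \ref{s:prelim} collects facts about nested CLE, and Section \ref{s:field} recalls the nesting field and states the theorem. In Section \ref{s:cascade} we construct the cascades and show that they are functions of the field. Section \ref{s:limit} treats their degenerate limit. Two renewal estimates are proved in the appendix.

\section{Preliminaries on nested conformal loop ensembles}\label{s:prelim}

Fix $\kappa\in(8/3,4]$. By conformal invariance we work in the unit disc $\D$. We write $|U|$ for area and $\CR(z,U)$ for the conformal radius. We use Koebe's distortion estimates freely, in particular $d(z,\partial U)\le\CR(z,U)\le4d(z,\partial U)$. All $\sigma$-algebras are completed. Constants $C,c$ may depend on $\kappa$, on the law of the weights, and on the test function or compact set at hand.

We need three properties of the non-nested CLE$_\kappa$, all from \cite{SW}.
\begin{enumerate}[(C1)]
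\item Its law is conformally invariant. Its loops are simple, and their closed interiors are disjoint subsets of $\D$. For each $r>0$ only finitely many have diameter larger than $r$. Each fixed point is almost surely surrounded.
\item Its loops are the outer boundaries of the outermost clusters of a Brownian loop soup, whose intensity depends on $\kappa$.
\item (Restriction.) Let $K$ be the union of the lines of a square grid. Remove from $\D$ the closure of the union of $K$ and of the interiors of the loops that meet $K$. Given these loops, the other loops form independent CLE$_\kappa$ in the components of the remaining set.
\end{enumerate}
The \emph{carpet} is the set of points of $\D$ that lie in the interior of no loop.

The nested ensemble is obtained by sampling independent copies inside each loop and repeating. Let $\U_n$ be the set of interiors of the loops of generation $n$, with $\U_0=\{\D\}$, and let $U_n(z)$ be the one containing $z$. Independently of the loops, give each $U\in\U_n$, $n\ge1$, a weight $\xi_U$. The weights are i.i.d.\ copies of a variable $\xi$ with $\E[\xi^2]<\infty$. Set
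\[
S_n(z)=\sum_{k=1}^n\xi_{U_k(z)},\qquad R_n(z)=\CR(z,U_n(z))\le 1,\qquad \rho_n(z)=\sup_{w\in U_n(z)}|w-z|.
\]
Let $\F_n$ be generated by the loops and weights of the first $n$ generations, and let $\G$ be generated by the outermost loops without their weights.

For fixed $z$, the increments $\log(R_{n-1}(z)/R_n(z))$ are i.i.d.\ copies of a positive variable $T$. By \cite{SSW},
\begin{equation}\label{ssw}
\phi(\lambda):=\E[e^{\lambda T}]=\frac{-\cos(4\pi/\kappa)}{\cos\big(\pi\sqrt{(1-4/\kappa)^2+8\lambda/\kappa}\big)}
\qquad\text{for }\ \Re\lambda<\lambda_0:=1-\frac2\kappa-\frac{3\kappa}{32}.
\end{equation}
Note that $0<\lambda_0\le1/8$ and that $\phi(\lambda)\to\infty$ as $\lambda\uparrow\lambda_0$.

\subsection{Two useful estimates}

The first estimate says that a loop is rarely much larger than its conformal radius. We deduce it from the following known facts.

The whole-plane nested CLE$_\kappa$ of \cite{KW} is scale invariant. Given one of its loops around $0$, the loops inside it form a nested CLE$_\kappa$. The intensity of the loops around $0$ is thus a product of a Haar measure on dilations and a probability measure on shapes. For a loop $\ell$ with this shape law, the electrical thickness is $\vartheta=-\log\CR(0,\ell)-\log\CR(0,1/\ell)$, where each conformal radius is that of the region enclosed. Ang, Cai, Sun and Wu \cite{ACSW} computed its law. We only use that
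\begin{equation}\label{thick}
\E[e^{\lambda\vartheta}]<\infty\qquad\text{for }\lambda<1-\kappa/8 .
\end{equation}

\begin{lemma}\label{size}
Let $q=\phi(-3/2)^{1/6}<1$. Uniformly for $z$ in a compact subset of $\D$, $w\in\D$ and $n\ge0$,
\[
\E\big[R_n(z)^{-3/20}\rho_n(z)^{2/5}\big]\le Cq^n
\qquad\text{and}\qquad
\P(w\in U_n(z))\le Cq^n|z-w|^{-2/5}.
\]
\end{lemma}

\begin{proof}
The second bound follows from the first by Markov's inequality. By M\"obius invariance it suffices to prove the first for $z=0$.

Let $(\tilde U_k)_{k\in\mathbb Z}$ be the interiors of the whole-plane loops around $0$. Let $\tilde R_k$ be their conformal radii and $\tilde\rho_k$ their outer radii. The points $\log\tilde R_k$ form a stationary point process. Under its Palm measure the shapes form a stationary sequence, whose marginal is the shape law. Koebe's theorem applied to $1/\ell$ gives $\tilde\rho_k/\tilde R_k\le4e^{\vartheta}$. As $12/25<1-\kappa/8$, \eqref{thick} bounds the Palm expectation of $(\tilde\rho_n/\tilde R_n)^{12/25}$ uniformly in $n$.

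Now $\tilde U_n=\psi(U_n(0))$, where $\psi:\D\to\tilde U_0$ is conformal and fixes $0$, and $U_n(0)$ comes from an independent ensemble in $\D$. Since $|\psi(w)|\ge|\psi'(0)||w|/4$, we have $\rho_n/R_n\le4\tilde\rho_n/\tilde R_n$. H\"older's inequality then gives
\[
\E\big[R_n^{1/4}(\rho_n/R_n)^{2/5}\big]\le\E\big[R_n^{3/2}\big]^{1/6}\,\E\big[(\rho_n/R_n)^{12/25}\big]^{5/6}\le Cq^n.\qedhere
\]
\end{proof}

The second estimate is a two-point bound that remains sharp as the exponent approaches $\lambda_0$.

\begin{lemma}\label{two}
Consider a CLE$_\kappa$ in a bounded simply connected domain $U$, and let $R(z)$ be the conformal radius of the loop around $z$. For all $\delta\in[0,\lambda_0)$ and Borel $E\subset U$,
\[
\Big\|\int_ER(z)^{-\delta}dz\Big\|_{L^2}\le C\phi(\delta)\Big(|E|^{1-\delta/2}+\int_E\CR(z,U)^{-\delta}dz\Big),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
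For $z\ne w$ put $r_z=\min(|z-w|/2,d(z,\partial U))$, and define $r_w$ likewise. Construct the CLE from a loop soup. The Brownian loops contained in $B(z,r_z)$ and those contained in $B(w,r_w)$ form independent soups, and hence define independent CLEs in these discs.

Removing Brownian loops can only shrink the CLE loop around a point. Thus $R(z)\ge r_ze^{-T'}$ and $R(w)\ge r_we^{-T''}$, with $T',T''$ independent copies of $T$. It follows that
\[
\E[R(z)^{-\delta}R(w)^{-\delta}]\le C\phi(\delta)^2\big(|z-w|^{-\delta}+\CR(z,U)^{-\delta}\big)\big(|z-w|^{-\delta}+\CR(w,U)^{-\delta}\big).
\]
Integrate over $E\times E$, using $\int_E|z-w|^{-s}dw\le C|E|^{1-s/2}$ for $0\le s\le1/4$.
\end{proof}

\section{Overview of the nesting field and the main result}\label{s:field}

\subsection{The nesting field}

Let $S^\eps(z)$ be the sum of the weights of the loops that surround $B(z,\eps)$. We take the following from \cite[Theorem 1.1]{MWW}.

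\begin{thm}\label{mww}
In any simply connected domain $U\subsetneq\mathbb C$ there is a random distribution $h^U$ such that, for every $g\in C_c^\infty(U)$, almost surely $(S^\eps-\E S^\eps,g)\to(h^U,g)$ as $\eps\to0$. It is a measurable and conformally invariant function of the weighted nested CLE$_\kappa$.
\end{thm}

We write $h=h^\D$. The unweighted nesting field is the case $\xi=1$. Put $a=\E[\xi]/\E[T]$ and
\[
H^U=h^U+a\log\CR(\cdot,U).
\]
For $U\in\U_n$, these symbols refer to the fields built from the loops strictly inside $U$.

\begin{lemma}\label{field}
\begin{enumerate}[(i)]
\item For smooth $g$ supported in a fixed compact subset of $\D$, we have $\E(h,g)=0$ and
\[
\E[(h,g)^2]\le C\iint|g(z)||g(w)||z-w|^{-2/5}\,dz\,dw.
\]
\item Almost surely, $H^\D=S_n+H^U$ in each $U\in\U_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The process $m_n(z)=S_n(z)+a\log(R_n(z)/R_0(z))$ is a centred random walk with finite variance. Let $\nu(z)$ be the first $n$ with $B(z,\eps)\not\subset U_n(z)$. This is an integrable stopping time, and for small $\eps$,
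\[
S^\eps(z)=m_{\nu}(z)+\zeta(z)+a\log(R_0(z)/\eps),\qquad \zeta(z)=a\log(\eps/R_\nu(z))-\xi_{U_\nu(z)} .
\]
We have $R_\nu\le4\eps$ and $R_{\nu-1}\ge\eps$. The walk $\log R_n$ has exponential tails and spends a bounded expected time in each unit interval. Hence $\E[\zeta(z)^2]\le C$.

Given $\F_n$, the next increments of $m(z)$ and $m(w)$ are independent unless $w\in U_n(z)$. By Lemma \ref{size},
\[
|\E[m_{\nu(z)}(z)m_{\nu(w)}(w)]|\le C\sum_{n\ge0}\P(w\in U_n(z))\le C|z-w|^{-2/5}.
\]
So the stated bound holds for $S^\eps-\E S^\eps$, uniformly in $\eps$. Both claims pass to the limit.

(ii) On a compact subset of $U$ and for small $\eps$, $S^\eps$ is the sum of $S_n$ and of the corresponding quantity for the ensemble in $U$. By Lemma \ref{blackwell}, the mean of $S^\eps(z)$ for the ensemble in $U$, minus its mean for the ensemble in $\D$, converges locally uniformly to $a\log(\CR(z,U)/\CR(z,\D))$. Now apply Theorem \ref{mww} in both domains.
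\end{proof}

\subsection{The main result}

From now on we assume one of the following.
\begin{enumerate}[(A)]
\item $\xi>0$ almost surely, and $\E[\xi^2]<\infty$.
\item $\E[e^{s|\xi|}]<\infty$ for some $s>0$, and $\E[e^{it\xi}]$ is positive for all real $t$ and tends to $0$ as $t\to\infty$.
\end{enumerate}

\begin{thm}\label{main}
Let $\kappa\in(8/3,4]$ and assume \textup{(A)} or \textup{(B)}. Then the nested CLE$_\kappa$ and all its weights are measurable functions of $h$. In particular, the nesting field determines the nested CLE$_\kappa$.
\end{thm}

The heart of the matter is the first generation.

\begin{propn}\label{outer}
Under \textup{(A)} or \textup{(B)}, the carpet of the outermost loops is a measurable function of $h$.
\end{propn}

We first explain why this is enough.

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{outer}]
The domains $U\in\U_1$ are the components of the complement of the carpet, so they are determined by $h$. By Lemma \ref{field}(ii), so is $\xi_U+h^U$. After mapping $U$ to $\D$, this is $\xi_U$ plus a field with the law of $h$. If we can separate these two terms, the theorem follows by induction on the generation.

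Let $\psi$ be a hyperbolic automorphism of $\D$. Let $g_0$ be a smooth probability density with compact support, and let $g_j$ be its push-forward by the $j$-th iterate of $\psi$. The sequence $X_j=(h,g_j)$ is stationary, centred and square integrable. We claim that $\E[X_0X_j]\to0$.

First, $\E[X_j|\G]$ is an equivariant function of the loop soup in (C2). This Poisson process is mixing under $\psi$, because the iterates of $\psi$ move any compact set away from itself. Hence $\E\big[\E[X_0|\G]\,\E[X_j|\G]\big]\to0$.

Second, given $\G$, the variables $X_0$ and $X_j$ are independent unless the closed interior of some outermost loop meets the supports of both $g_0$ and $g_j$. By (C1) this has probability tending to $0$. By uniform integrability, the mean of the conditional covariance tends to $0$ as well.

This proves the claim, and so $n^{-1}\sum_{j\le n}X_j\to0$ in $L^2$. Along a deterministic subsequence, the averages $n^{-1}\sum_{j\le n}(h+b,g_j)$ therefore converge to $b$, almost surely and simultaneously for all constants $b$. This recovers $\xi_U$, and hence $h^U$.
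\end{proof}

\section{The chaos of the nesting field as a multiplicative cascade}\label{s:cascade}

\subsection{Convergence of the cascades}

Set $p=6/5$, so that $p\lambda_0\le3/20$ and $2(p-1)=2/5$. The function $1/\phi$ maps $[0,\lambda_0)$ onto $(0,1]$ and has negative derivative. Its inverse thus extends analytically to a complex neighbourhood $\mathcal N$ of $(0,1]$, on which its real part is less than $\lambda_0$.

Write $\Lambda=\Lambda(\gamma)=\E[e^{\gamma\xi}]$. Call $\gamma\in\mathbb C$ \emph{admissible} if
\[
\E|e^{\gamma\xi}|^p\le q^{-1/2},\qquad |\Lambda|\le1,\qquad\Lambda\in\mathcal N .
\]
For such $\gamma$, let $\Delta=\Delta(\gamma)$ be the value of this inverse at $\Lambda$, so that $\Lambda\phi(\Delta)=1$. Put $\delta=\Re\Delta$. Since $|\phi(\Delta)|\ge1$, we have $0\le\delta<\lambda_0$. For $f\in C_c^\infty(\D)$ define
\[
M_n^\gamma(f)=\int f(z)\,e^{\gamma S_n(z)}R_n(z)^{-\Delta}\,dz .
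\]
By \eqref{ssw} this is an $\F_n$-martingale. For $\kappa=4$ and weights $\pm\pi$, the equation $\Lambda\phi(\Delta)=1$ gives $\Delta=-\gamma^2/2$, and we recognise the formula of \cite{APS}.

\begin{propn}\label{conv}
There is a constant $C$ such that for all admissible $\gamma$ and all $n\ge0$,
\[
\|M^\gamma_{n+1}(f)-M^\gamma_n(f)\|_{L^p}\le C\big(1+|\Lambda|\phi(\delta)\big)\,q^{n/(2p)} .
\]
In particular $M_n^\gamma(f)$ converges in $L^p$ to a limit $M^\gamma(f)$. The convergence is uniform over the admissible $\gamma$ with $\Lambda\in(0,1]$, for which $|\Lambda|\phi(\delta)=1$.
\end{propn}

\begin{proof}
Let $K$ be the support of $f$. For $U\in\U_n$ set $I(U)=|U|^{p-1}\int_{U\cap K}R_n^{-p\delta}$. Since $|U_n(z)|\le\pi\rho_n(z)^2$, Lemma \ref{size} gives
\begin{equation}\label{sumI}
\E\sum_{U\in\U_n}I(U)\le Cq^n .
\end{equation}
Moreover,
\begin{equation}\label{jensen}
\Big(\int_{U\cap K}R_n^{-\delta}\Big)^p\le I(U)\qquad\text{and}\qquad|U\cap K|^{p(1-\delta/2)}\le CI(U).
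\end{equation}
The first bound is Jensen's inequality. The second holds because $p(1-\delta/2)\ge1$ and $R_n\le C|U|^{1/2}$ on $U$.

Write $M^\gamma_{n+1}(f)-M^\gamma_n(f)=J_1+J_2$, where
\begin{align*}
J_1&=\sum_{U\in\U_n}\int_Uf\,e^{\gamma S_n}\big(\Lambda R_{n+1}^{-\Delta}-R_n^{-\Delta}\big),\\
J_2&=\sum_{U\in\U_{n+1}}(e^{\gamma\xi_U}-\Lambda)\int_Uf\,e^{\gamma S_n}R_{n+1}^{-\Delta}.
\end{align*}
The terms of $J_1$ are independent and centred given $\F_n$. The terms of $J_2$ are independent and centred given $\F_n$ and the loops of generation $n+1$. For such terms, the von Bahr--Esseen inequality \cite{BE} bounds the $p$-th moment of the sum by a constant times the sum of the $p$-th moments.

The weights are independent of the loops, and $\E|e^{\gamma S_n}|^p\le q^{-n/2}$. Using Lemma \ref{two} in each $U\in\U_n$, followed by \eqref{jensen}, we get
\[
\E|J_1|^p\le C\big(1+|\Lambda|\phi(\delta)\big)^pq^{-n/2}\,\E\sum_{U\in\U_n}I(U).
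\]
Directly from \eqref{jensen},
\[
\E|J_2|^p\le Cq^{-n/2}\,\E\sum_{U\in\U_{n+1}}I(U).
\]
We conclude by \eqref{sumI}.
\end{proof}

\subsection{Identification for small imaginary parameters}

Fix a smooth radial probability density $\theta$ with compact support in $\D$, and let $\theta_{z,\eps}(w)=\eps^{-2}\theta((w-z)/\eps)$. For real $t$ put
\[
X_\eps^U(z)=\exp\big(it[(H^U,\theta_{z,\eps})-a\log\eps]\big),\qquad X_\eps=X^\D_\eps .
\]
Note that $\gamma=it$ is admissible when $|t|$ is small.

\begin{propn}\label{ident}
There is $t_0>0$ such that for $|t|<t_0$ and $\gamma=it$ the following holds. For some $c(t)\ne0$ and every $f\in C_c^\infty(\D)$,
\[
Z_\eps:=c(t)^{-1}\eps^{-\Delta}\int f(z)X_\eps(z)\,dz\ \longrightarrow\ M^{it}(f)\qquad\text{weakly in }L^2\text{ as }\eps\to0 .
\]
In particular, $M^{it}(f)$ is a measurable function of $h$.
\end{propn}

As in \cite{APS}, we compute conditional expectations given $\F_n$. The role of the Gaussian formula for the mean is played by the next lemma, whose proof we postpone.

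\begin{lemma}\label{mean}
There are $\eta\in(0,\lambda_0)$ and $t_0>0$ such that for $|t|<t_0$ we have $\delta<\eta/2$, and there is $c(t)\neq0$ with
\[
\E[X^U_\eps(z)]=c(t)(\eps/R)^\Delta+O\big((\eps/R)^\eta\big),\qquad R=\CR(z,U).
\]
This holds uniformly over bounded simply connected $U$, $z\in U$ and $\eps\le R/8$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{ident}]
Decrease $t_0$ so that $\phi(4\delta)q<1$. By Lemmas \ref{field}(ii) and \ref{mean},
\begin{equation}\label{condX}
\E[X_\eps(z)\,|\,\F_n]=c(t)e^{itS_n(z)}(\eps/R_n(z))^\Delta+O\big((\eps/R_n(z))^\eta\big)
\end{equation}
when $\eps\le R_n(z)/8$. This is also true when $\eps>R_n(z)/8$, since $|X_\eps|=1$ and $\delta<\eta$. As $\E[R_n(z)^{-\eta}]$ is bounded on the support of $f$, for each $n$ we obtain
\begin{equation}\label{condZ}
\E[Z_\eps|\F_n]\to M^{it}_n(f)\qquad\text{in }L^1 .
\end{equation}

We next check that $Z_\eps$ is bounded in $L^2$. For $z\ne w$, let $k$ be the first generation with $U_k(z)\ne U_k(w)$, and let $m=\min(R_k(z),R_k(w))$. We claim that
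\[
\big|\E[X_\eps(z)\overline{X_\eps(w)}\,|\,\F_k]\big|\le C(\eps/m)^{2\delta}.
\]
If $\eps>m/8$ this is trivial. Otherwise the two factors are conditionally independent, and Lemma \ref{mean} applies to each of them.

By the Cauchy--Schwarz inequality and Lemma \ref{size},
\[
\E[R_k(z)^{-2\delta}]\le\sum_{n\ge1}\E[R_n(z)^{-4\delta}]^{1/2}\,\P(w\in U_{n-1}(z))^{1/2}
\le C|z-w|^{-1/5}\sum_{n\ge1}(\phi(4\delta)q)^{n/2}.
\]
The same bound holds for $R_k(w)$. It is integrable in $(z,w)$, and so $\sup_\eps\E|Z_\eps|^2<\infty$.

By \eqref{condZ}, any weak subsequential limit $Z$ satisfies $\E[Z|\F_n]=M_n^{it}(f)$ for all $n$. The $\F_n$ generate the whole weighted ensemble, and so $Z=M^{it}(f)$. The last assertion follows because $L^2(\sigma(h))$ is weakly closed.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mean}]
Take $|t|\le1$, and let $v(\tau)=\E[X^\D_{e^{-\tau}}(0)]$ for $\tau>0$.

\emph{Reduction to the disc.} Put $x=\eps/R\le1/8$, and let $\psi:\D\to U$ be conformal with $\psi(0)=z$ and $\psi'(0)=R$. By conformal invariance, $(h^U,\theta_{z,\eps})$ has the law of $(h,\tilde\theta)$, where $\tilde\theta=|\psi'|^2\,\theta_{z,\eps}\circ\psi$.

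By Koebe's estimates, $\tilde\theta-\theta_{0,x}$ is supported in $B(0,4x)$ and bounded by $C/x$. Lemma \ref{field}(i) then gives $\|(h,\tilde\theta-\theta_{0,x})\|_{L^2}\le Cx^{4/5}$. Also $\log\CR(\cdot,U)=\log R+O(x)$ on $B(z,\eps)$. Therefore
\begin{equation}\label{dist}
\big|\E[X^U_\eps(z)]-v(\log(1/x))\big|\le Cx^{1/2}.
\end{equation}

\emph{A renewal equation.} Define $g_t$ by
\[
v(\tau)=\Lambda\,\E[v(\tau-T);\,T<\tau]+g_t(\tau).
\]
To bound $g_t$, condition $X^\D_{e^{-\tau}}(0)$ on $\F_1$, with $T=-\log R_1(0)$. On $\{T\le\tau-\log8\}$ use Lemma \ref{field}(ii) and \eqref{dist}. On the complement use $|X_\eps|=1$ and $|v|\le1$. This gives
\[
|g_t(\tau)|\le C\,\E\big[e^{-(\tau-T)/2}\wedge1\big]\le C\phi(\lambda_0/2)e^{-\lambda_0\tau/2},
\]
uniformly in $t$. For small $|t|$, Lemma \ref{renewal} now yields
\[
v(\tau)=c(t)e^{-\Delta\tau}+O(e^{-\eta\tau}),\qquad c(t)=\frac1{\Lambda\phi'(\Delta)}\int_0^\infty e^{\Delta\tau}g_t(\tau)\,d\tau .
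\]
By dominated convergence, $c$ is continuous at $0$. Since $g_0(\tau)=\P(T\ge\tau)$, we have $c(0)=1$, so $c(t)\neq0$ for small $|t|$. Combining this with \eqref{dist} and $\eta<1/2$ proves the lemma.
\end{proof}

\subsection{Analytic continuation}

For $t>0$ set
\[
\gamma_t=-t\quad\text{under (A)},\qquad\qquad\gamma_t=it\quad\text{under (B)}.
\]
Then $\Lambda_t:=\Lambda(\gamma_t)$ lies in $(0,1)$ and tends to $0$ as $t\to\infty$. (Under (B), $\Lambda_t=1$ would make the characteristic function periodic.) Thus $\gamma_t$ is admissible, and $\delta_t:=\Delta(\gamma_t)$ is real and tends to $\lambda_0$.

\begin{cor}\label{meas}
For all $t>0$ and $f\in C_c^\infty(\D)$, the variable $M^{\gamma_t}(f)$ is a measurable function of $h$.
\end{cor}

\begin{proof}
Let $Z$ be bounded with $\E[Z|h]=0$, and put $F(\gamma)=\E[ZM^\gamma(f)]$. It is enough to show that $F(\gamma_t)=0$ for every such $Z$. By Proposition \ref{ident}, $F(it)=0$ for $|t|<t_0$.

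The functions $\gamma\mapsto\E[ZM_n^\gamma(f)]$ are continuous on the sets of admissible parameters used below, and analytic in their interiors. This follows from dominated convergence and Morera's theorem. By Proposition \ref{conv} they converge locally uniformly, so $F$ has the same properties.

Under (B), all $\gamma$ in a connected open neighbourhood of the ray $\{it:t>0\}$ are admissible. Since $F$ vanishes on a segment of this ray, it vanishes on the whole ray.

Under (A), $\gamma$ is admissible whenever $\Re\gamma\le0$ and $\Lambda(\gamma)\in\mathcal N$. One component of $\{\Re\gamma<0,\ \Lambda(\gamma)\in\mathcal N\}$ contains both the negative real axis and a small half-disc centred at $0$. The function $F$ is continuous up to the diameter of this half-disc and vanishes there. By Schwarz reflection it vanishes on the whole component.
\end{proof}

\section{The degenerate regime and the carpet}\label{s:limit}

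Let $B$ be an open disc with $\overline B\subset\D$. Fix a non-negative $f\in C_c^\infty(\D)$ with $\{f>0\}=B$. By Proposition \ref{conv}, the family $(M^{\gamma_t}(f))_{t>0}$ is bounded in $L^p$. Let $\Xi_B$ be a weak limit in $L^p$ along some sequence $t\to\infty$. By Corollary \ref{meas}, $\Xi_B$ is a measurable function of $h$.

\begin{propn}\label{detect}
Almost surely, $\Xi_B=0$ if $\overline B$ does not meet the carpet, and $\Xi_B>0$ if $B$ meets the carpet.
\end{propn}

\begin{proof}[Proof of Proposition \ref{outer} assuming Proposition \ref{detect}]
The complement of the carpet in $\D$ is the union of the discs $B$ with rational centre and radius such that $\overline B\subset\D$ and $\Xi_B=0$.
\end{proof}

To prove Proposition \ref{detect}, we first show that only the outermost loops contribute to $\Xi_B$. We then prove positivity by a zero-one argument.

\subsection{The weights and the inner loops disappear}

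For every $n\ge1$,
\[
Y_t:=\E[M_n^{\gamma_t}(f)\,|\,\G]=\Lambda_t\int f(z)R_1(z)^{-\delta_t}\,dz\ \ge0 .
\]
In particular, $(Y_t)$ is bounded in $L^p$.

\begin{lemma}\label{weak}
As $t\to\infty$, $M^{\gamma_t}(f)-Y_t\to0$ weakly in $L^p$. Hence $\Xi_B$ is also a weak limit of $Y_t$, and it is non-negative and $\G$-measurable.
\end{lemma}

\begin{proof}
The convergence in Proposition \ref{conv} is uniform in $t$. So we may replace $M^{\gamma_t}$ by $M_n^{\gamma_t}$ for a fixed $n\ge1$.

Enumerate $\U_1$ as $U^1,U^2,\dots$ in a $\G$-measurable way. Let $\xi^j$ be the weight of $U^j$, and let $\Gamma^j$ be the weighted ensemble inside $U^j$, mapped conformally to $\D$. The $\sigma$-algebra $\G$ and all the $\xi^j$ and $\Gamma^j$ are mutually independent. Put
\[
m^j_t=\int_{U^j}fR_1^{-\delta_t},\qquad W^j_t=\int_{U^j}f\,e^{\gamma_t(S_n-\xi^j)}R_n^{-\delta_t},\qquad D^j_t=e^{\gamma_t\xi^j}W^j_t-\Lambda_tm^j_t .
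\]
Then $W_t^j$ depends only on $\G$ and $\Gamma^j$, and $\E[W^j_t|\G]=m^j_t$. Also $M_n^{\gamma_t}(f)-Y_t=\sum_jD_t^j$.

By \eqref{sumI} and \eqref{jensen}, $\E[m_t^j]$ is bounded in $t$. So is $\E|W^j_t|$. Under (A) this is because $W^j_t\ge0$. Under (B) we have $|W^j_t|\le|D^j_t|+m^j_t$, and $D^j_t$ is a conditional expectation of $M_n^{\gamma_t}(f)-Y_t$, which is bounded in $L^p$.

Next, $\E[\alpha(\xi)e^{\gamma_t\xi}]\to0$ for every bounded measurable $\alpha$. Under (A) this is dominated convergence. Under (B) it holds for trigonometric polynomials, and these are dense in $L^1$ of the law of $\xi$.

Now let $Z=Z_0\prod_{j\le k}\alpha_j(\xi^j)\beta_j(\Gamma^j)$, where all factors are bounded and $Z_0$ is $\G$-measurable. We have $\E[ZD^j_t]=0$ for $j>k$. For $j\le k$, independence gives
\[
|\E[ZD^j_t]|\le C\,\big|\E[\alpha_j(\xi)e^{\gamma_t\xi}]\big|\,\E|W^j_t|+C\Lambda_t\E[m^j_t]\longrightarrow0 .
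\]
Such variables $Z$ span a dense subspace of the dual of $L^p$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{detect}}

Suppose first that $\overline B$ misses the carpet. Then $R_1$ is bounded below on $\overline B$, and so $Y_t\to0$. The family $(Y_t)$ is uniformly integrable, so Lemma \ref{weak} gives $\Xi_B=0$ almost surely on this event.

For the second assertion, let $K_j$ be the square grid of mesh $2^{-j}$. Let $\G_j$ be generated by the outermost loops that meet $K_j$. These $\sigma$-algebras increase to $\G$. Let $E_j\in\G_j$ be the event that one of the components $V$ in (C3) satisfies $\overline V\subset B$.

\subsubsection*{If $B$ meets the carpet, then $E_j$ occurs for all large $j$}
Choose an open disc $B'$ that meets the carpet, with $\overline{B'}\subset B$. Take $j$ so large that every closed grid square meeting $B'$ lies in $B$. If one of these squares contains an outermost loop in its interior, then $E_j$ occurs.

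Suppose that none does. Let $Q$ be one of these squares, and let $Q'$ be a closed square contained in the interior of $Q$. If the closed interior of an outermost loop meets $Q'$, then it also meets $\partial Q$. By (C1) there are finitely many such closed interiors, they are disjoint, and their union is dense in $Q'$. By connectedness, one of them contains $Q'$. Letting $Q'$ grow, we see that it contains $Q$.

Thus the connected set $B'$ is covered by finitely many disjoint closed interiors, and hence by a single one. Being open, $B'$ lies in the interior of that loop. This contradicts the choice of $B'$.

\subsubsection*{On $E_j$, the conditional probability that $\Xi_B>0$ is bounded below}
On $E_j$, choose such a component $V$ and a point $x\in V$ in a $\G_j$-measurable way. Put $r=d(x,\partial V)/2$ and
\[
\hat Y_t=\Lambda_t\,r^{\delta_t-2}\int_{B(x,r)}R_1(z)^{-\delta_t}\,dz .
\]
Then $Y_t\ge\omega\hat Y_t$, where $\omega=r^2\min_{\overline V}f$ is positive and $\G_j$-measurable.

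On $B(x,r)$ we have $r\le\CR(\cdot,V)\le12r$. Recall that $\Lambda_t\phi(\delta_t)=1$. By (C3), \eqref{ssw} and Lemma \ref{two}, there are absolute constants $c_1,C_1>0$ such that on $E_j$, for all $t$,
\[
\E[\hat Y_t\,|\,\G_j]\ge c_1,\qquad\E[\hat Y_t^2\,|\,\G_j]\le C_1 .
\]

Let $A=\{\Xi_B=0\}$ and $F=E_j\cap\{\P(A^c|\G_j)<c_1^2/C_1\}$. The conditional Cauchy--Schwarz inequality gives
\[
\E[Y_t\1_{A\cap F}]\ge\E\Big[\1_F\,\omega\Big(c_1-\sqrt{C_1\P(A^c|\G_j)}\Big)\Big].
\]
By Lemma \ref{weak}, the left-hand side tends to $\E[\Xi_B\1_{A\cap F}]=0$ along our sequence. The right-hand side does not depend on $t$, and its integrand is positive on $F$. Hence $\P(F)=0$. In other words, $\P(A^c|\G_j)\ge c_1^2/C_1$ almost surely on $E_j$.

Finally, $A\in\G$ by Lemma \ref{weak}, so L\'evy's zero-one law gives $\P(A^c|\G_j)\to\1_{A^c}$ almost surely. Therefore $A^c$ occurs almost surely on the event that $B$ meets the carpet. Since $\Xi_B\ge0$, this completes the proof of Proposition \ref{detect}, and with it that of Theorem \ref{main}.\qed

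\begin{remark}\label{limits}
Two cases of the question in \cite{MWW} should be singled out as not covered. For fair $\pm1$ weights, $\Lambda(it)=\cos t$ first vanishes at $t=\pi/2$. There $e^{it\xi}$ does not become weakly small, so the proof of Lemma \ref{weak} breaks down. For $\kappa>4$ there is no loop soup construction, and we lack a substitute for Lemma \ref{two}.
\end{remark}

\appendix
\section{Renewal estimates}

\begin{lemma}\label{blackwell}
Let $N^U_\eps(z)$ be the number of loops surrounding $B(z,\eps)$ in a nested CLE$_\kappa$ in a simply connected domain $U\subset\D$. As $\eps\to0$, locally uniformly in $z\in U$,
\[
\E N^U_\eps(z)-\E N^\D_\eps(z)\longrightarrow\frac1{\E[T]}\log\frac{\CR(z,U)}{\CR(z,\D)} .
\]
\end{lemma}

\begin{proof}
Put $I_n=-\log d(0,\partial U_n(0))$ and $N(\tau)=\sum_{n\ge1}\P(I_n\le\tau)$. The function $N$ is non-decreasing. By conformal invariance and Koebe's estimates, $\E N_\eps^U(z)$ lies between two values of the form $N(\log(\CR(z,U)/\eps)+o(1))$, locally uniformly in $z$. So it is enough to show that $N(\tau+s)-N(\tau)\to s/\E[T]$ as $\tau\to\infty$, for each $s>0$.

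Fix $k$. For $n\ge k$, the domain $U_n(0)$ is the image of an independent copy of $U_k(0)$ under the uniformising map of $U_{n-k}(0)$. Koebe's estimates give
\[
|I_n+\log R_{n-k}(0)-I'|\le Ce^{-I'},
\]
where $I'$ has the law of $I_k$ and is independent of $R_{n-k}(0)$.

Condition on $I'$ and apply Blackwell's renewal theorem to the non-lattice walk $-\log R_n(0)$. By dominated convergence, every limit point of $N(\tau+s)-N(\tau)$ is within $2C\,\E[e^{-I_k}]/\E[T]$ of $s/\E[T]$. Now let $k\to\infty$.
\end{proof}

\begin{lemma}\label{renewal}
There is $\eta\in(0,\lambda_0/2)$ such that the following holds for all complex $\Lambda$ close enough to $1$ with $|\Lambda|\le1$. Let $\Delta$ be the root of $\Lambda\phi(\Delta)=1$ near $0$. Then $|\Delta|<\eta/2$. Moreover, if $v$ is bounded and measurable on $(0,\infty)$ and
\[
v(\tau)=\Lambda\,\E[v(\tau-T);\,T<\tau]+g(\tau),\qquad g(\tau)=O(e^{-\lambda_0\tau/2}),
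\]
then
\[
v(\tau)=\frac{e^{-\Delta\tau}}{\Lambda\phi'(\Delta)}\int_0^\infty e^{\Delta s}g(s)\,ds+O(e^{-\eta\tau}).
\]
\end{lemma}

\begin{proof}
By \eqref{ssw}, $|\phi(\lambda)|\le Ce^{-c\sqrt{|\Im\lambda|}}$ for $|\Re\lambda|\le\lambda_0/2$. In particular $T$ has a continuous density $\varpi$, and $\phi\ne1$ on the imaginary axis away from $0$.

For small $\eta$, the only zero of $1-\phi$ in the strip $|\Re\lambda|\le\eta$ is therefore the simple zero at $0$. By Rouch\'e's theorem, for $\Lambda$ near $1$ the only zero of $1-\Lambda\phi$ in this strip is $\Delta$. It is simple, and $|\Delta|<\eta/2$.

Iterating the equation gives $v=g+k*g$, where $k=\sum_{n\ge1}\Lambda^n\varpi^{*n}$. Fourier inversion gives
\[
k(\tau)=\frac1{2\pi i}\int_{\Re\lambda=-\eta}e^{-\lambda\tau}\frac{\Lambda\phi(\lambda)}{1-\Lambda\phi(\lambda)}\,d\lambda .
\]
Moving the contour to $\Re\lambda=\eta$, we get $k(\tau)=e^{-\Delta\tau}/(\Lambda\phi'(\Delta))+O(e^{-\eta\tau})$. Convolving with $g$ yields the result.
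\end{proof}

\end{document}
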